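# Estimating the loss of any estimator: Stein's program without smoothness

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $y\sim N(\mu,I_n)$. Stein's formula estimates the error of a weakly differentiable estimator of $\mu$, but it fails for best subset selection and other procedures that search over models. We show that no regularity is needed. An explicit black-box algorithm consistently estimates the realized loss and realized degrees of freedom of every measurable estimator. It also tunes any finite family, including best subset selection with an arbitrary design, to within a factor $1+\delta$ of the oracle loss plus $\tilde O(\sqrt n)$.

We prove three complementary results. The risk and the usual degrees of freedom of best subset selection cannot be estimated consistently in general. The losses of $M$ arbitrary estimators can be estimated simultaneously if and only if $\log M=o(\sqrt n)$. Under a moment condition, the minimax root mean squared error of loss estimation is of exact order $n^{7/8}$.

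## 1. Introduction

We observe $y=\mu+\varepsilon$, where $\varepsilon\sim N(0,I_n)$. The noise variance is known and normalized to one. An *estimator* is any Borel map $f:\mathbb R^n\to\mathbb R^n$. Its *loss* and *realized degrees of freedom* are
$$L=|f(y)-\mu|^2,\qquad D=\langle\varepsilon,f(y)-\mu\rangle .$$
Their expectations are the risk and the usual degrees of freedom $\mathrm{df}(f)=\sum_i\mathrm{Cov}(f(y)_i,y_i)$. They satisfy
$$L=|y-f(y)|^2+2D-|\varepsilon|^2. \tag{1}$$

Degrees of freedom matter because, through (1), they turn training error into an estimate of true error, which can then be used for tuning. Tibshirani [19] computed the degrees of freedom of best subset selection for orthogonal designs and asked what model search costs in general. We address the question behind that one: **can the error of a fit be estimated from the data that produced it, after an arbitrary search?**

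### Previous results

**Smooth estimators.** Stein's unbiased risk estimate (SURE) [16] requires weak differentiability. Bellec and Zhang [2] computed its mean squared error as an estimate of $L$. Their formula gives error $O(\sqrt n)$ for 1-Lipschitz estimators with risk $O(n)$. They also proved oracle inequalities for tuning Lipschitz estimators.

**Discontinuous estimators.** The extensions of Stein's identity in [8, 12, 19, 20] contain boundary terms that depend on the unknown $\mu$. A consistent estimate is known for hard thresholding [5].

For least squares after selecting at most $k$ of $p$ variables, Tian [17, arXiv version] estimates the risk with error $O(n^{3/4})$. This assumes $k^2\log p=O(\sqrt n)$ and squared bias of order $\sqrt n$. These assumptions force the risk itself to be $O(\sqrt n)$.

**Arbitrary estimators.** Perturbation methods go back to Breiman, Ye and Efron [3, 21, 6]. The coupled bootstrap [13] and its antithetic version [11] are unbiased for the error at an inflated noise level. Their convergence to SURE as the added noise vanishes requires weak differentiability.

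Baraud, Giraud and Huet [1] select among arbitrary estimators. Their bound loses a constant factor and adds a complexity term that can be of order $n$.

To my knowledge, no consistent loss estimate was known for arbitrary estimators, or for best subset selection with arbitrary design and signal.

### New results

Throughout, $c,C$ denote positive absolute constants. For estimators $f_1,\dots,f_M$, put
$$d_j=|f_j(y)-\mu|,\qquad L_j=d_j^2,\qquad K=\log(eM),\qquad R(\mu)=\mathbb E_\mu\min_jL_j .$$
Given estimates $\hat d_j$, write $\mathrm{err}=\max_j|\hat d_j-d_j|$. Statistics may be randomized.

**Theorem 1.** *Let $f_1,\dots,f_M$ be arbitrary estimators. With suitable parameters, the algorithm of Section 2 has each of the following guarantees.*

*(a) If $K\le\sqrt n$, then using $O(n^{1/4})$ evaluations of each $f_j$,*
$$\sup_{\mu\in\mathbb R^n}\mathbb E_\mu\,\mathrm{err}^2\le Cn^{3/4}\sqrt K .$$

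*(b) If $0<\delta\le1$, then using $O(\delta^{-2})$ evaluations of each $f_j$, for every $\mu$,*
$$\mathbb E_\mu\,\mathrm{err}^2\le\delta^2R(\mu)+C\delta^{-2}K\sqrt{n\log(en)} .$$

There is no smoothness, stability, sparsity or moment assumption. For a single estimator with risk $O(n)$, part (a) gives $\mathbb E|\hat d^2-L|=O(n^{7/8})$.

**Corollary 2.** *Let $0<\delta\le1$. Explicit procedures satisfy the following bounds for every $\mu$.*

*(i) Loss and degrees of freedom. For any estimator,*
$$\mathbb E|\hat L-L|+\mathbb E|\hat D-D|\le\delta\,\mathbb EL+C\delta^{-3}\sqrt{n\log(en)} .$$

*(ii) Tuning. For any $M$ estimators, the selected index $\hat\jmath$ satisfies*
$$\mathbb EL_{\hat\jmath}\le(1+\delta)\,\mathbb E\min_jL_j+C\delta^{-3}K\sqrt{n\log(en)} .$$

*(iii) Selected contrasts. For any Borel unit vector $v(y)$, the contrast $\langle v(y),\mu\rangle$ is estimated with mean squared error at most $Cn^{3/4}$.*

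For best subset selection with any design and any number of predictors, apply (ii) to the subset sizes $0,\dots,n$. The selected fit competes with the size that is best for the realized data. Subtracting the rank of the selected model from $\hat D$ estimates the realized version of the search degrees of freedom of [19].

Part (iii) gives intervals of length $O(n^{3/8})$, at any fixed unconditional coverage level, after any known selection rule. Scheffé's intervals have length of order $\sqrt n$.

It is essential that the targets are the realized quantities.

**Theorem 3.** *For all large $n$ there is an invertible $n\times n$ design $X$ with the following property. Let $f(y)=X\hat\beta$, where $\hat\beta$ minimizes $\frac12|y-X\beta|^2+16\|\beta\|_0$. Let $\psi(\mu)$ be either the risk of $f$ or $\mathrm{df}(f)$. Then every statistic $T$ satisfies*
$$\sup_{|\mu|^2\le33n}\mathbb P_\mu\big(|T-\psi(\mu)|\ge cn\big)\ge0.4 .$$

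On this ball the risk is $O(n)$. Thus $L$ and $D$ can be estimated to within $O(n^{7/8})$, while their expectations cannot be estimated to within $o(n)$.

The last two theorems give the limits of loss estimation.

**Theorem 4.** *For all large $n$ and all $M$, there are estimators with $|f_j(y)-y|\le\sqrt n$ for which every procedure satisfies*
$$\sup_\mu\mathbb P_\mu\Big(\mathrm{err}^2\ge c\min\{n,(nK)^{2/3}\}\Big)\ge c .$$
*Hence $\mathrm{err}=o_P(\sqrt n)$ is achievable uniformly over all means and all families of size $M$ if and only if $\log M=o(\sqrt n)$.*

**Theorem 5.** *Let $\mathcal F_n$ be the class of estimators with $\sup_\mu\mathbb E_\mu L^2\le4n^2$. For all large $n$,*
$$cn^{7/4}\le\sup_{f\in\mathcal F_n}\ \inf_T\ \sup_\mu\ \mathbb E_\mu(T-L)^2\le Cn^{7/4}.$$

## 2. The algorithm

Add the estimator $f_0(y)=y$ to the family. The parameters are an integer $H\ge1$ and a number $0<\tau\le1/(2\sqrt n)$. Set $h=\tau/(H+1)$. Ties are broken by the smallest index.

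A **pass of length $J$ from $y$** consists of three steps.

1. Draw independent $z_1,\dots,z_{J+1}\sim N(0,I_n)$. Set $y_0=y$ and
$$y_k=y_{k-1}+\sqrt h\,z_k,\qquad w_k=y_{k-1}-z_k/\sqrt h .$$
2. Let $u_J$ be the point nearest to $w_{J+1}$ among $f_0(y_{J+1}),\dots,f_M(y_{J+1})$.
3. For $k=J,\dots,1$, let $u_{k-1}$ be the point nearest to $w_k$ on the union of the lines
$$u_k+\mathbb R\,(f_j(y_k)-u_k),\qquad 0\le j\le M.$$

Run a pass from $y$ with $J$ uniform on $\{1,\dots,H\}$, obtaining $u_0,u_1,z_1$. Run a second such pass with fresh randomness, and call its endpoint $u'$. Output
$$\hat b=|y-u_1|^2-n+\frac2{\sqrt h}\langle z_1,u_1-u'\rangle,\qquad \hat d_j=\Big(|f_j(y)-u_0|^2+\hat b\Big)_+^{1/2}. \tag{2}$$

The idea is as follows. The vector $w_k$ acts as held-out data for the fits at $y_k$. Each large correction in step 3 moves $u_k$ closer to $\mu$, so at most steps no large correction is available. At such a step, $u_k-\mu$ is nearly orthogonal to every $f_j(y_k)-u_k$.

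The total added noise is too small to be detected reliably. The same near-orthogonality therefore holds at the original $y$, where there is no held-out data. Formula (2) is then Pythagoras' theorem. We never need $f_j(y_1)$ to be close to $f_j(y)$.

Several ingredients are known. The noise splitting is that of [18, 17, 13]. The potential argument is the standard one for online least squares [4], and the random length is an online-to-batch device [9]. The statistic $\hat b$ is a form of Monte Carlo SURE [15]. The new step is to run online learning backward along the noise path and transfer its guarantee to the unperturbed data.

## 3. Proofs of Theorem 1 and Corollary 2

Write $\nu(x)=x/|x|$, with $\nu(0)=0$. Let $\varphi_s$ be the density of $N(0,sI_n)$. Fix $\mu$ and define
$$R_\tau=\sup_{|s-1|\le\tau}\int\min_{0\le j\le M}|f_j(\mu+x)-\mu|^2\,\varphi_s(x)\,dx .$$
Because $f_0$ is included, $R_\tau\le3n/2$.

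### Two Gaussian lemmas

**Lemma 6.** *If $1-\tau\le a\le1\le b\le1+\tau$, then $\varphi_1\le e^{1/4}(\varphi_a+\varphi_b)$ everywhere.*

*Proof.* We have
$$\log\frac{\varphi_s(x)}{\varphi_1(x)}=-\frac n2\Big(\log s+\frac1s-1\Big)-\frac12\Big(\frac1s-1\Big)(|x|^2-n). \tag{3}$$
For $|s-1|\le\tau$,
$$0\le\log s+1/s-1\le(s-1)^2/s\le2\tau^2.$$
So the first term of (3) lies in $[-1/4,0]$. The second is nonnegative for $s=a$ if $|x|^2\le n$, and for $s=b$ otherwise. ∎

**Lemma 7.** *Let $x\sim N(\mu,sI_n)$ with $|s-1|\le\tau$, and let $z\sim N(0,I_n)$ be independent of $x$. Put $x^+=x+\sqrt hz$ and $w=x-z/\sqrt h$. Let $v_0,\dots,v_M$ have norm at most one and depend only on $\mu$, $x^+$ and randomness independent of $(x,z)$. Then*
$$\mathbb E\max_j\langle v_j,w-\mu\rangle^2\le CK/h .$$

*Proof.* Gaussian regression gives
$$w-\mu=\frac{s-1}{s+h}(x^+-\mu)+\zeta,$$
where $\zeta$ is a centered Gaussian vector, independent of $x^+$, with covariance at most $(s+1/h)I_n$. The first term has mean squared norm $n(s-1)^2/(s+h)\le1/2$.

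Conditionally on the $v_j$, the $M+1$ variables $\langle v_j,\zeta\rangle$ are centered Gaussians with variance at most $C/h$. Their largest square has mean at most $CK/h$. ∎

### Near-orthogonality at the original data

For a pass, define
$$v_{jk}=\nu(f_j(y_k)-u_k),\qquad\gamma_k=\max_{0\le j\le M}|\langle v_{jk},u_k-\mu\rangle| .$$

**Proposition 8.** *For a pass of uniformly random length from $y\sim N(\mu,I_n)$,*
$$\mathbb E\big(\gamma_0^2+|u_0-u_1|^2\big)\le C\Big(\frac{R_\tau}H+\frac Kh\Big).$$

*Proof.* First consider a pass of full length $H$ from $y_0\sim N(\mu,sI_n)$, where $s\in\{1-\tau,1\}$. Each $y_k$ has variance $s+kh\in[1-\tau,1+\tau]$. Also, $u_k$ is a function of $y_k,z_{k+1},\dots,z_{H+1}$. By Lemma 7, the variables
$$\xi_k=\max_j|\langle v_{jk},w_k-\mu\rangle|,\qquad 1\le k\le H,$$
satisfy $\mathbb E\xi_k^2\le CK/h$.

*The starting point.* Let $f_*$ be the point nearest to $\mu$ among the $f_j(y_{H+1})$, and put
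$$\xi_*=\max_j|\langle\nu(f_j(y_{H+1})-f_*),w_{H+1}-\mu\rangle| .$$
Since $|u_H-w_{H+1}|\le|f_*-w_{H+1}|$,
$$|u_H-\mu|^2-|f_*-\mu|^2\le2\xi_*|u_H-f_*|\le2\xi_*\big(|u_H-\mu|+|f_*-\mu|\big).$$
Thus $|u_H-\mu|\le|f_*-\mu|+2\xi_*$. Lemma 7 gives
$$\mathbb E|u_H-\mu|^2\le2R_\tau+CK/h. \tag{4}$$

*One update.* We have $u_{k-1}=u_k+\langle v,w_k-u_k\rangle v$, where $v$ maximizes $|\langle v_{jk},w_k-u_k\rangle|$ among the $v_{jk}$. Put $a=\langle v,u_k-\mu\rangle$ and $b=\langle v,w_k-\mu\rangle$.

Maximality gives $|b-a|\ge\gamma_k-\xi_k$. Hence $\gamma_k\le|a|+2\xi_k$, and so $a^2\ge\gamma_k^2/2-4\xi_k^2$. It follows that
$$|u_{k-1}-\mu|^2=|u_k-\mu|^2-a^2+b^2\le|u_k-\mu|^2-\tfrac12\gamma_k^2+5\xi_k^2 .$$
Summing over $k$ and using $\gamma_0\le|u_0-\mu|$, we obtain
$$\sum_{k=0}^H\gamma_k^2\le2|u_H-\mu|^2+10\sum_{k=1}^H\xi_k^2 .$$
Also $|u_{k-1}-u_k|\le\gamma_k+\xi_k$. Together with (4), this yields
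$$\sum_{k=0}^{H-1}\mathbb E\big(\gamma_k^2+|u_k-u_{k+1}|^2\big)\le C(R_\tau+HK/h). \tag{5}$$

*Transfer.* Let $\Psi_J(x)\ge0$ be the expectation of $\gamma_0^2+|u_0-u_1|^2$ for a pass of length $J$ from the fixed point $\mu+x$.

The part of the full pass with indices at least $k$ is itself a pass of length $H-k$ from $y_k$. So the $k$th summand in (5) equals $\int\Psi_{H-k}\,\varphi_{s+kh}$.

Since $1-\tau+kh\le1\le1+kh$, Lemma 6 gives
$$\frac1H\sum_{J=1}^H\int\Psi_J\,\varphi_1\le\frac{e^{1/4}}H\sum_{s\in\{1-\tau,1\}}\ \sum_{k=0}^{H-1}\int\Psi_{H-k}\,\varphi_{s+kh}.$$
The left side is the expectation in the proposition. Apply (5) for both values of $s$. ∎

### Proof of Theorem 1

Expanding the square gives
$$\big|d_j^2-|f_j(y)-u_0|^2-|u_0-\mu|^2\big|\le2\gamma_0|f_j(y)-u_0| .$$
Therefore
$$\Big|d_j-\big(|f_j(y)-u_0|^2+|u_0-\mu|^2\big)^{1/2}\Big|\le2\gamma_0 .$$
The same inequality for the second pass gives $|u'-\mu|\le d_j+2\gamma_0'$. Set
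$$B_j=\big(|f_j(y)-u_0|^2+|u_1-\mu|^2\big)^{1/2},\qquad\Delta=2\gamma_0+2\gamma_0'+|u_0-u_1| .$$
Then, for every $j$,
$$|B_j-d_j|\le\Delta,\qquad|u_1-\mu|\le B_j,\qquad|u'-\mu|\le B_j+\Delta. \tag{6}$$

Expanding the definition of $\hat b$ gives the identity
$$\hat b-|u_1-\mu|^2=(|\varepsilon|^2-n)-2\langle w_1-\mu,u_1-\mu\rangle-\frac2{\sqrt h}\langle z_1,u'-\mu\rangle .$$
Put $Q=\big||\varepsilon|^2-n\big|$ and
$$\Gamma=2|\langle w_1-\mu,\nu(u_1-\mu)\rangle|+2h^{-1/2}|\langle z_1,\nu(u'-\mu)\rangle| .$$
The vector $w_1$ is independent of $u_1$, and $z_1$ is independent of $u'$. So $\mathbb E\Gamma^2\le C/h$. Also $\mathbb EQ\le\sqrt{2n}\le1/h$. By the identity and (6),
$$|\hat d_j^2-B_j^2|\le2\Gamma B_j+Q+\Gamma\Delta .$$

For nonnegative numbers, $|x^2-t^2|\le at+b$ implies $|x-t|\le a+\sqrt b$, because $x+t\ge\max(t,|x-t|)$. Hence
$$\mathrm{err}\le\Delta+2\Gamma+\sqrt{Q+\Gamma\Delta}.$$
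Proposition 8 now gives the general bound
$$\boxed{\ \mathbb E\,\mathrm{err}^2\le C\Big(\frac{R_\tau}H+\frac{HK}\tau\Big).\ } \tag{7}$$

For (a), take $\tau=1/(2\sqrt n)$ and $H=\lceil n^{1/4}/\sqrt K\rceil$, and use $R_\tau\le3n/2$.

For (b), take $\tau=1/(2\sqrt{n\log(en)})$. By the chi-square tail bound, there is a constant $C_1$ such that the set
$$\big\{x:\big||x|^2-n\big|\le C_1\sqrt{n\log(en)}\big\}$$
has $\varphi_s$-probability at least $1-n^{-2}$ whenever $|s-1|\le\tau$.

On this set, (3) gives $\varphi_s\le C\varphi_1$. Off it, the minimum in the definition of $R_\tau$ is at most $|x|^2$, and contributes at most $C$ by Cauchy–Schwarz. So $R_\tau\le C(R(\mu)+1)$. Take $H=\lceil C_2\delta^{-2}\rceil$ in (7), with $C_2$ large. ∎

### Proof of Corollary 2

For (i), put $\hat L=\hat d^2$ and $\hat D=(\hat L-|y-f(y)|^2+n)/2$. Then
$$|\hat L-L|\le2d\,\mathrm{err}+\mathrm{err}^2\le\delta L+2\,\mathrm{err}^2/\delta,$$
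and (1) gives $|\hat D-D|\le(|\hat L-L|+Q)/2$.

For (ii), let $\hat\jmath$ minimize $\hat d_j$ over $1\le j\le M$. Then $d_{\hat\jmath}\le\min_jd_j+2\,\mathrm{err}$, so
$$L_{\hat\jmath}\le(1+\delta)\min_jL_j+8\,\mathrm{err}^2/\delta .$$
In both cases, apply Theorem 1(b) and replace $\delta$ by $\delta/9$.

For (iii), modify the pass. Start at $u_J=y_{J+1}$, and at step $k$ use the single line $u_k+\mathbb Rv(y_k)$. The proof of Proposition 8 applies with $v(y_k)$ in place of $v_{jk}$, and with $\mathbb E|u_H-\mu|^2\le3n/2$ in place of (4). The parameters of Theorem 1(a) give $\mathbb E\langle v(y),u_0-\mu\rangle^2\le Cn^{3/4}$. ∎

**Remark.** For small fixed $\delta$, a remainder of order $\sqrt n$ in Corollary 2(i) is necessary even for $f\equiv0$. This is the classical obstruction to small confidence balls [10]. Compare $\mu=0$ with $\mu$ uniform on $\{\pm n^{-1/4}\}^n$. The losses are $0$ and $\sqrt n$, while the chi-square divergence between the two laws of $y$ is $\cosh(n^{-1/2})^n-1<1$. So the remainder is optimal up to a factor $\sqrt{\log n}$.

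## 4. Proof of Theorem 3

Let $q=n^{-1/2}(1,\dots,1)^\top$ and $X_\eta=I-(1-\eta)qq^\top$, with $\eta>0$. Best subset selection minimizes $|y-P_Sy|^2+32|S|$, where $P_S$ projects onto the span of the columns in $S$.

For the full set, $P_S=I$. For a proper subset $S$, the corresponding columns of $X_0$ are linearly independent. So as $\eta\downarrow0$, $P_S$ converges to a rank-$|S|$ projection onto a subspace of $q^\perp$.

Two distinct limiting projections tie only on a null set. The fits therefore converge almost everywhere, and their norms are bounded by $|y|$. Hence the risk and degrees of freedom converge at each $\mu$. We analyze the limiting estimator, and now write $P_S$ for the limiting projections.

Take $\mu=tq$ and write $\varepsilon=\zeta q+\varepsilon_\perp$. Let $\hat S$ attain
$$G=\min_{S\text{ proper}}\big(|\varepsilon_\perp-P_S\varepsilon_\perp|^2+32|S|\big),$$
and put $V=|P_{\hat S}\varepsilon|^2$. The full model is selected on the event
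$$F=\{(t+\zeta)^2+G>32n\}.$$
On $F$, we have $L=D=|\varepsilon|^2$. Off $F$, we have $L=t^2+V$ and $D=V-t\zeta$.

Comparing $\hat S$ with the empty set gives $V\ge32|\hat S|$. Thus $V/8\le V/4-4|\hat S|$, and
$$\mathbb Ee^{V/8}\le\sum_{S\text{ proper}}\mathbb Ee^{|P_S\varepsilon|^2/4-4|S|}\le(1+\sqrt2e^{-4})^n .$$
By Jensen's inequality, $\mathbb EV\le8\sqrt2e^{-4}n<n/4$.

We have $0\le G\le|\varepsilon_\perp|^2$, and $|\nabla G|\le2|\varepsilon_\perp|$ almost everywhere. The Gaussian Poincaré inequality gives $\mathrm{Var}\,G\le4n$. Define $t_0>0$ by $t_0^2+1+\mathbb EG=32n$, so that $31n\le t_0^2\le32n$.

Fix a positive integer $b$ and put $t_\pm=t_0\pm b$. At $t_\pm$, the variable $(t+\zeta)^2+G-32n$ has mean $\pm2bt_0+b^2$ and, for large $n$, variance at most $Cn$. By Chebyshev's inequality, $F$ has probability at least $1-C/b^2$ at $t_+$ and at most $C/b^2$ at $t_-$.

All the above expressions for $L$ and $D$ have second moments at most $Cn^2$. Cauchy–Schwarz therefore gives
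$$\mathbb E_{t_+}L=n+O(n/b),\qquad\mathbb E_{t_+}D=n+O(n/b),$$
$$\mathbb E_{t_-}L\ge30n-O(n/b),\qquad\mathbb E_{t_-}D\le n/4+O(n/b).$$

Fix $b$ large, and for each large $n$ choose $\eta$ small enough. For $X_\eta$, both targets then differ by at least $n/2$ between $t_-q$ and $t_+q$.

Divide $[t_-,t_+]$ into intervals of length $1/10$. Across one of them, $\psi$ changes by at least $n/(40b)$. Any test between its endpoints errs with probability at least $\Phi(-1/20)>0.4$ at one of them, where $\Phi$ is the standard normal distribution function. So $T$ errs by at least $n/(80b)$ with that probability. ∎

## 5. Proof of Theorem 4

We use random Gaussian codes at capacity. The relevant fluctuations are those of finite-blocklength coding [14].

### One block

Let $m$ be a large even integer and suppose $1\le K\le\sqrt m$. Draw $N=2^{m/2}$ independent codewords $\theta_i\sim N(0,I_m)$. Give the mean the prior
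$$\tfrac12N(0,I_m)+\tfrac1{2N}\textstyle\sum_i\delta_{\theta_i}.$$
Let $p$ be the density of $N(0,2I_m)$ and $\varphi$ that of $N(0,I_m)$. Define
$$\Lambda(\theta,y)=\frac{\varphi(y-\theta)}{Np(y)},\qquad Z(y)=\sum_i\Lambda(\theta_i,y).$$
Then
$$\log\Lambda(\theta,y)=\tfrac14|y|^2-\tfrac12|y-\theta|^2=\tfrac12|\theta|^2-\tfrac14|y-2\theta|^2. \tag{8}$$

Given the code, $y$ has density $p(1+Z)/2$. The posterior gives weight $\Lambda(\theta_i,y)/(1+Z)$ to $\theta_i$, and weight $1/(1+Z)$ to the component $N(y/2,I_m/2)$.

For fixed $y$, the function $N\Lambda(\cdot,y)$ is the density of $N(y/2,I_m/2)$ relative to $N(0,I_m)$. In particular, $Z(y)$ has mean one over the code.

Call $\theta_i$ a *candidate* for $y$ if $Z(y)\le3$ and
$$e^{-K}\le\Lambda(\theta_i,y)\le1,\qquad|\theta_i-y/2|^2\ge m/4,\qquad|\theta_i|^2\le2m. \tag{9}$$
Its *weight* is $\Lambda(\theta_i,y)$ and its *direction* is $\nu(\theta_i-y/2)$. Let $W\in[0,3]$ be the total weight of the candidates.

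**Lemma 9.** *Averaging over the code and the data, $\mathbb EW\ge cK/\sqrt m$.*

*Proof.* The density of $y$ is at least $p/2$. At the cost of a factor two, we may therefore take $y\sim p$ independent of the code. Given $(y,\theta_i)$, the other values $\Lambda(\theta_{i'},y)$ sum to at most two with probability at least $1/2$, by Markov's inequality. Changing measure by $N\Lambda$ gives
$$\mathbb EW\ge\tfrac14\,\mathbb P^*\big((\theta,y)\text{ satisfies (9)}\big),$$
where under $\mathbb P^*$ we have $\theta\sim N(0,I_m)$ and $y=\theta+\varepsilon$.

Under $\mathbb P^*$, the last two conditions in (9) fail with probability at most $e^{-cm}$. Diagonalizing (8) shows that $\log\Lambda$ has the law of $\langle G,G'\rangle/\sqrt2$, for independent standard Gaussian vectors $G,G'$.

Given $G$ with $m/2\le|G|^2\le2m$, this is a centered normal variable with variance in $[m/4,m]$. It lies in $[-K,0]$ with probability at least $cK/\sqrt m$. ∎

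We will use the following observation twice. Let $\mu,\mu'$ be independent posterior draws, and fix a set of candidates of total weight $W'$. With posterior probability at least $W'/4$, $\mu$ is one of these candidates; call its direction $v$. With conditional probability at least $1/8$, $\mu'$ comes from the Gaussian component and satisfies $\langle\mu'-y/2,v\rangle\le0$. Hence, with posterior probability at least $W'/32$,
$$\langle\mu-\mu',v\rangle\ge\sqrt m/2\quad\text{for a direction $v$ from the set.} \tag{10}$$

### Many blocks

It suffices to treat $K\le c_1\sqrt n$ for a small constant $c_1$, since larger families can be padded with the identity estimator.

Let $m$ be the largest even integer not exceeding $c_0(nK)^{2/3}$. Use $\lfloor n/m\rfloor$ independent blocks with independent codes, and set the remaining coordinates of $\mu$ to zero. Let $S$ be the total candidate weight over all blocks.

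Choose $c_0$, and then $c_1$, small enough that $K\le\sqrt m$, $m\le n$ and, by Lemma 9, $\mathbb ES\ge1$. Since $\mathrm{Var}\,S\le3\,\mathbb ES$, the Paley–Zygmund inequality gives $\mathbb P(S\ge1/2)\ge1/16$.

Choose the first $M$ candidates, or all of them if there are fewer. Each has weight at least $1/(eM)$, so their total weight is at least $\min(S,1/e)$. Embed their directions $v_j$ in $\mathbb R^n$, put $v_j=0$ for unused indices, and define
$$f_j(y)=y-\sqrt n\,v_j(y).$$

Let $\mu$ be the true mean, and let $\mu'$ be a conditionally independent posterior draw. The blocks are independent under the posterior. So (10) holds for some $v_j$ with probability at least
$$c_2=\tfrac1{16}\big(1-e^{-1/(32e)}\big).$$

Both $\varepsilon=y-\mu$ and $\varepsilon'=y-\mu'$ are standard Gaussian. Except with probability $64/m$, both squared norms are within $\sqrt{nm}/4$ of $n$. When this and (10) hold,
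$$d_j(\mu)^2-d_j(\mu')^2=|\varepsilon|^2-|\varepsilon'|^2+2\sqrt n\langle\mu-\mu',v_j\rangle\ge\sqrt{nm}/2,$$
and $d_j(\mu)+d_j(\mu')\le5\sqrt n$.

For large $n$, we can therefore fix the codes so that
$$\max_j|d_j(\mu)-d_j(\mu')|\ge\sqrt m/10$$
with probability at least $c_2/2$. On this event, any procedure has error at least $\sqrt m/20$ for one of $\mu,\mu'$. These two are exchangeable given the data and the procedure's output. So under the prior, $\mathbb P(\mathrm{err}\ge\sqrt m/20)\ge c_2/4$.

This proves the lower bound. The final assertion of the theorem follows by combining it with Theorem 1(a). ∎

## 6. Proof of Theorem 5

### Upper bound

Take a finitely supported prior, with posterior mean $\bar\mu(y)$ and posterior covariance $\Sigma(y)=\nabla\bar\mu(y)$. Gaussian integration by parts gives
$$\mathbb E\big[(|\varepsilon|^2-n)|\bar\mu-\mu|^2\big]=2\,\mathbb E\langle\varepsilon,\Sigma(\bar\mu-\mu)\rangle=2\,\mathbb E\,\mathrm{tr}\,\Sigma^2 .$$
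For the second equality, write $\varepsilon=(y-\bar\mu)+(\bar\mu-\mu)$ and condition on $y$. This is a form of the known formula for the derivative of the minimum mean squared error; see [7].

Since $\bar\mu-\mu=\varepsilon-\mathbb E[\varepsilon\mid y]$, we have $\mathbb E|\bar\mu-\mu|^4\le Cn^2$. Cauchy–Schwarz gives
$$\mathbb E\,\mathrm{tr}\,\Sigma^2\le Cn^{3/2}.$$

Let $f\in\mathcal F_n$ and $g=f(y)-y$, so that $\sup_\mu\mathbb E_\mu|g|^4\le Cn^2$. The statistic $T=|g|^2+2\langle g,y-\bar\mu\rangle+n$ has finite risk at every mean, and
$$L-T=2\langle g,\bar\mu-\mu\rangle+|\varepsilon|^2-n .$$
Its Bayes risk is at most
$$8\,\mathbb E\,g^\top\Sigma g+4n\le8\big(\mathbb E|g|^4\ \mathbb E\,\mathrm{tr}\,\Sigma^2\big)^{1/2}+4n\le C_0n^{7/4}.$$
By the minimax theorem for finite parameter sets, every finite set of means admits a statistic with risk at most $2C_0n^{7/4}$ on that set.

Now consider the sets
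$$\mathcal K_\mu=\{T\in L^2(\mathbb P_0):\mathbb E_\mu(T-L)^2\le2C_0n^{7/4}\}.$$
They are convex, and they are closed by Fatou's lemma and the equivalence of $\mathbb P_\mu$ and $\mathbb P_0$. So they are weakly closed. The set $\mathcal K_0$ is bounded, hence weakly compact. Every finite subfamily containing $\mathcal K_0$ has a common point, so the whole family does. This proves the upper bound.

### Lower bound

Use one block from Section 5, with $m=2\lfloor n/2\rfloor$ and $K=1$. Let $A\subset\mathbb R^m$ be the set of data points that have a candidate. We need $A$ to be rare under every mean.

**Lemma 10.** *With probability at least $1-2e^{-m}$ over the code, $\sup_\mu\mathbb P_\mu(A)\le C/\sqrt m$.*

*Proof.* By (8) and (9), $A$ lies in the ball of radius $5\sqrt m$. For $|\mu|>7\sqrt m$, this gives $\mathbb P_\mu(A)\le C/m$. It remains to treat the ball $\mathcal B=\{|\mu|\le7\sqrt m\}$.

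Put
$$\kappa_\mu(\theta)=\mathbf 1\{|\theta|^2\le2m\}\ \mathbb P_\mu\big(-1\le\log\Lambda(\theta,y)\le0\big),$$
so that $\mathbb P_\mu(A)\le\sum_i\kappa_\mu(\theta_i)$.

Every noncentral $\chi^2_m$ density is at most $C/\sqrt m$, since the variable has an independent $\chi^2_{m-1}$ summand. The second form of (8) therefore gives $\kappa_\mu\le C/\sqrt m$. For fixed $y$, a change of measure and the first form of (8) give
$$N\,\mathbb P_{\theta\sim N(0,I)}(-1\le\log\Lambda\le0)\le e\,\mathbb P_{\theta\sim N(y/2,I/2)}(-1\le\log\Lambda\le0)\le C/\sqrt m .$$
Consequently $\mathbb E\sum_i\kappa_\mu(\theta_i)\le C/\sqrt m$.

Call $\theta$ *close* to $\mu$ if $|\theta|^2\le2m$ and $\log\Lambda(\theta,\mu)>m/6$.

*Close codewords.* For $|\theta|^2\le2m$, the function $\log\Lambda(\theta,\cdot)$ is $5\sqrt m$-Lipschitz on $\mathcal B$. Take a $(\sqrt m/120)$-net of $\mathcal B$ with at most $e^{Cm}$ points. A codeword close to $\mu$ has $\Lambda>e^{m/8}$ at the nearest net point.

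At each net point, the expected number of such codewords is at most $e^{-m/8}$, because $\mathbb EZ=1$. By independence, there are $r$ or more with probability at most $e^{-rm/8}$. Take $r$ to be a large constant. With probability at least $1-e^{-m}$, every $\mu\in\mathcal B$ has fewer than $r$ close codewords. They contribute at most $C/\sqrt m$.

*Other codewords.* If $|\theta|^2\le2m$ and $\theta$ is not close to $\mu\in\mathcal B$, then
$$\log\Lambda(\theta,\mu+\varepsilon)\le m/6-\tfrac12\langle\varepsilon,\mu-2\theta\rangle-\tfrac14|\varepsilon|^2 .$$
For the right side to reach $-1$, we need $|\varepsilon|^2\le5m/6$ or $\frac12|\langle\varepsilon,\mu-2\theta\rangle|\ge m/24-1$. Hence $\kappa_\mu(\theta)\le\beta:=e^{-cm}$.

The total contribution $U_\mu$ of the codewords not close to $\mu$ is thus a sum of independent terms in $[0,\beta]$. So $\mathbb Ee^{U_\mu/\beta}\le e^{2\mathbb EU_\mu/\beta}$, and
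$$\mathbb P\big(U_\mu>2\,\mathbb EU_\mu+m^{-1/2}\big)\le\exp(-m^{-1/2}e^{cm}).$$
Take a union bound over an $m^{-1/2}$-net of $\mathcal B$, which has at most $e^{Cm\log m}$ points. This proves the claimed bound on that net. It extends to $\mathcal B$ because $\mu\mapsto\mathbb P_\mu(A)$ is 1-Lipschitz. ∎

Let $v(y)$ be the direction of the first candidate, and zero if there is none. Define
$$f(y)=y-\alpha m^{5/8}v(y).$$
For a code satisfying Lemma 10, Minkowski's inequality gives
$$(\mathbb E_\mu L^2)^{1/4}\le(n^2+2n)^{1/4}+C\alpha\sqrt m\qquad\text{for all }\mu.$$
So $f\in\mathcal F_n$ for a small constant $\alpha$ and all large $n$.

By Lemma 9, the probability of $A$, averaged over the code and the prior, is at least $\mathbb EW/3\ge c/\sqrt m$. The first candidate has weight at least $1/e$. Hence (10) holds for $v(y)$ with probability at least $c/\sqrt m$.

The exceptional codes in Lemma 10 and the event $|y-\mu'|^2>2n$ have total probability $o(m^{-1/2})$. We can therefore fix a code with $f\in\mathcal F_n$ for which, with probability at least $c/\sqrt m$,
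$$L(\mu)-L(\mu')=|\varepsilon|^2-|\varepsilon'|^2+2\alpha m^{5/8}\langle\mu-\mu',v\rangle\ge\alpha m^{9/8}-2n .$$
By exchangeability, every statistic $T$ has Bayes risk
$$\mathbb E(T-L)^2\ge\tfrac14\,\mathbb E\big(L(\mu)-L(\mu')\big)^2\ge c\,m^{9/4}m^{-1/2}\ge cn^{7/4}.\qquad∎$$

## 7. What remains open

The threshold $\log M=o(\sqrt n)$ and the mean squared rate in Theorem 5 are sharp. The typical error is not yet determined: for one estimator, Theorems 1 and 4 place the worst-case error in $|f(y)-\mu|$ between $n^{1/3}$ and $n^{3/8}$.

The upper bound in Theorem 5 is nonconstructive. For the explicit algorithm, we proved the rate $n^{7/8}$ in mean absolute error.

We also do not know whether the remainder of order $\sqrt n$, which is necessary for estimating a loss, is necessary for tuning.
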